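\documentclass[a4paper,10pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,amsthm,hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}

\newcommand{\Fq}{{\mathbb F}_q}
\newcommand{\QQ}{\mathcal Q}
\newcommand{\HH}{\mathcal H}
\newcommand{\VV}{\mathcal V}
\newcommand{\XX}{\mathcal X}
\newcommand{\EE}{\mathcal E}
\newcommand{\FF}{\mathcal F}
\newcommand{\nn}{\mathbf n}
\newcommand{\mm}{\mathfrak m}
\newcommand{\ev}{\mathrm{ev}}

\title{Ovoids of $Q(6,q)$ in characteristic three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every sufficiently large power $q$ of $3$, we show that the only ovoids of the parabolic quadric $Q(6,q)$ are the unitary ovoid and the Ree--Tits ovoid. No hypothesis is made on the symmetries or on the equations of the ovoid.
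\end{abstract}

\maketitle

\section{Introduction}

Let $Q(6,q)$ be the set of rational points of a smooth quadric $\QQ\subset\mathbb P^6$ over $\Fq$. An \emph{ovoid} is a subset which meets every plane of the quadric in exactly one point or, equivalently, a set of $q^3+1$ pairwise non-orthogonal points. These sets are also the ovoids of the split Cayley hexagon $H(q)$. Two families are known, both for $q=3^m$. One is the unitary ovoid of Thas \cite{thas80} and Kantor \cite{kantor}, with group $\mathrm{PSU}_3(q)$. The other, for odd $m$, is the Ree--Tits ovoid \cite{tits,thas81}, which consists of the absolute points of a polarity of $H(q)$. Whether there are any others has been an open problem since these constructions.

There are no ovoids if $q$ is even \cite{thas81} or a prime greater than $3$ \cite{okeefe,bgs}. In characteristic $3$, earlier classification results assume a large group, as in \cite{kleidman} for $2$-transitive ovoids and in \cite{btv} for translation ovoids, or equations of low degree, as in \cite{bdg}. For arbitrary ovoids, Ball, Govaerts and Storme \cite{bgs} proved that hyperplane sections have $1$ point modulo the characteristic. Our main result is the following.

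\begin{thm}\label{main}
There is an integer $m_0$ such that, if $q=3^m$ with $m\geq m_0$, every ovoid of $Q(6,q)$ is projectively equivalent to the unitary ovoid or, when $m$ is odd, to the Ree--Tits ovoid.
\end{thm}

The proof uses a compactness argument and gives no value for $m_0$, so finitely many fields of characteristic $3$ are left undecided.

In section \ref{divisibility} we use Stickelberger's congruence to show that hyperplane sections have $1$ point modulo $q$. In section \ref{equations} we go one $3$-adic digit further, and find equations of bounded degree which relate each point of the ovoid to a single one of its Frobenius conjugates. They carry a spinor. We show in section \ref{degenerate} that it does not vanish, and in section \ref{nondegenerate} we identify the ovoid inside the hexagon that it defines.

Two of the ingredients come from earlier work. Lemma \ref{frame} is the case of equality in the $p$-rank bound of Blokhuis and Moorhouse \cite{bm}. The $p$-adic study of incidence maps through Teichm\"uller monomials and their types follows Chandler, Sin and Xiang \cite{csx}. For standard facts on highest weights, including Steinberg's tensor product theorem, we refer to \cite{jantzen}.

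\section{Divisibility of the hyperplane sections}\label{divisibility}

Throughout, $O$ is an ovoid and $q=3^m$ is large. Let $k=\bar{\mathbb F}_3$, $S=k[a,b,x,f,y,g,t]$ and $V=S_1$. Put $r_0=ab$, $r_1=xf$, $r_2=yg$ and
$$
Q=t^2+r_0+r_1+r_2,\qquad \Delta=\partial_t^2+\partial_a\partial_b+\partial_x\partial_f+\partial_y\partial_g .
$$
A \emph{frame} is an image of the basis $(a,b,x,f,y,g,t)$ under $\mathrm{SO}_7(k)$. The \emph{weight} of a monomial is $w=(\deg_a-\deg_b,\deg_x-\deg_f,\deg_y-\deg_g)$, and $|w|$ is its $\ell^1$-norm. For $F\in S_d$ we have
\begin{equation}\label{comm}
\Delta(QF)=Q\Delta F+(d-1)F .
\end{equation}
Write $\langle u,v\rangle=\Delta(uv)$ for $u,v\in V$, and $\varphi=\Delta^2:S_4\to k$. Then $\varphi(u_1u_2u_3u_4)$ is twice the sum of the three products $\langle u_i,u_j\rangle\langle u_{i'},u_{j'}\rangle$. The form $\varphi$ kills the multiples of $Q$ and of the cubes $u^3$. It gives a non-degenerate pairing on the $27$-dimensional space $L=S_2/kQ$.

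Let $\bar S$ be the quotient of $S$ by the ideal of cubes. For a monomial $z^\beta\in\bar S$ put $*z^\beta=z^\alpha/\alpha!$, where $\alpha_i=2-\beta_i$. Then $*\Delta=Q*$ and $*Q=\Delta*$.

\begin{lemma}\label{trunc}
\begin{enumerate}
\item If $w$ has a zero coordinate, the part of $\bar S$ of weight $w$ is free over $k[Q]/(Q^3)$ and over $k[\Delta]/(\Delta^3)$.
\item The quotient $\bar S_d/Q\bar S_{d-2}$ is zero for $d\geq11$, and is a line for $d=10$.
\item The kernel of $\varphi$ in $\bar S_4$ is $\Delta\bar S_6$. The kernel of $\Delta$ in $\bar S_3$ is $\Delta^2\bar S_7$, and it is spanned by the forms $a^2x$ of all frames.
\end{enumerate}
\end{lemma}

\begin{proof}
In (1) the space has a tensor factor $k[r_i]/(r_i^3)$, which gives the claim for $Q$. Applying $*$ gives it for $\Delta$. Up to symmetry, the monomials of degree at most $4$ not covered by (1) are $axy$, $axyt$ and $a^2xy$. So $Q$ is injective in degrees $\leq3$, its kernel in degree $4$ is $kQ^2$, and the kernel of $Q^2$ in degree $3$ is $QV$. The product pairing $\bar S_d\times\bar S_{14-d}\to k$ now gives (2). The apolarity pairing, under which $Q$ and $\Delta$ are adjoint, gives the two kernels in (3). Finally, a cubic apolar to every $a^2x$ has zero differential on the cone $Q=0$. It is then a cube on this normal variety, so it lies in $QV$ modulo cubes.
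\end{proof}

We take one copy of the variables for each \emph{place} $i\in\mathbb Z/m$. The copy $F^{(i)}$ of $F\in S$ is viewed as the function $z\mapsto F(z^{3^i})$ on $\Fq^7$. Polynomials over the Witt ring of $k$ are evaluated at Teichm\"uller representatives. In both cases the cube of a variable at place $i$ can be replaced by the same variable at place $i+1$; we call this a \emph{carry}. A polynomial is \emph{reduced} if it admits no carry.

We only sum polynomials $G$ of a multidegree $(d_i)$ with $\sum d_i3^i\equiv0\pmod{q-1}$. Put $\deg G=\sum d_i$ and
$$
s_i=7-\frac1{q-1}\sum_{n=0}^{m-1}d_{i+n}3^n,\qquad D(G)=14m-\deg G=2\sum_i s_i .
$$
Then $14-d_i=3s_{i+1}-s_i$, and a carry into place $i$ increases $s_i$ by $1$. We say that $G$ is \emph{high at $i$} if $s_i\geq3$, and \emph{high} if it is high at some place.

Let $\chi:\Fq^7\to\mathbb Z$ be $1$ on the non-zero vectors above $O$, $1-q$ at the origin and $0$ elsewhere. Its Fourier transform is
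$$
\hat\chi(z)=q\,(\#(O\cap z^\perp)-q^2-1).
$$
A hyperbolic hyperplane contains $q^2+1$ points of $O$, and a tangent one contains $1$ or $q^2+1$. So $q^3$ divides $\hat\chi$ outside the set $\EE$ of elliptic $z$, which is a level set of the quadratic character of $Q$. Let $\varpi^2=-3$, and put
$$
I(G)=\sum_z\hat\chi(z)G(z),\qquad c(F)=\varpi^{\deg F}\sum_z\chi(z)F(z).
$$
For a set $J$ of places, $\Delta_J$ and $Q_J$ denote the products of the copies of $\Delta$ and $Q$ at these places.

\begin{lemma}\label{cost}
Let $v$ be an even integer such that $\varpi^v$ divides $\hat\chi$. Let $G=\Delta_JG'$ and $n=D(G)+2\#J$.
\begin{enumerate}
\item If $n>v$, then $\varpi^{v+2}$ divides $I(G)$.
\item Suppose that $\varpi^{v+2}$ divides $I$ on all high polynomials. If $n>v+2$ and $G$ is high at two places, then $\varpi^{v+4}$ divides $I(G)$.
\end{enumerate}
\end{lemma}

\begin{proof}
In both cases only $G$ modulo $3$ matters. Suppose that $G'=z^3G''$ for a variable $z$ at place $i$, with copy $z'$ at place $i+1$. Then $G\equiv z'\Delta_JG''$. This is $\Delta_J(z'G'')$ plus, if $i+1\in J$, a term in the image of $\Delta_{J\setminus\{i+1\}}$. Neither $n$ nor any $s_i$ has decreased, so we may assume that $G'$ is reduced.

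In one variable, the Fourier transform of $z^\beta$ with $0<\beta<q-1$ is a Gauss sum times $z^\alpha$, where $\alpha=q-1-\beta=\sum\alpha_i3^i$. By Stickelberger's congruence in the form of \cite{gk}, this sum is $-\varpi^{\sum\alpha_i}/\prod\alpha_i!$ times a unit $\equiv1\pmod 3$. The transforms of $z^{q-1}-1$ and $1$ are $-1$ and $q-qz^{q-1}$. For a reduced monomial $Z$, let $[Z]$ be obtained by replacing each factor $z^{q-1}$ by $z^{q-1}-1$. Then
\begin{equation}\label{stick}
I([Z])=-u_Z\,c(*Z)+\sum q^e u\,c(Z'),\qquad u_Z\equiv1\pmod3,
\end{equation}
where each term of the sum has $e\geq1$, a unit $u$, and $\deg Z'=D(Z)-2me$. By induction on the degree, $\varpi^v$ divides all values of $c$. The terms of $Z-[Z]$ have all their $s_i$ larger than those of $Z$. Hence $\varpi^{D(Z)}$ divides $I(Z)$, and $\varpi^{D(Z)+2m}$ divides $I(Z-[Z])$. In case (2) we also get that $\varpi^{v+2}$ divides $c(*Z)$ for high $Z$. So it suffices to prove the lemma for $c(*G)$ in place of $I(G)$.

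Each $Q^{(i)}$ is divisible by $3$ on the support of $\chi$, so $\varpi^n$ divides $c(Q_J\cdot{*G'})$. Write $Q_J\cdot{*G'}=*G+3F_0+F_1$, where $F_0$ is reduced and $F_1$ is a sum of non-reduced monomials. Each carry extracts a factor $-3$ from $c$, which proves (1). For (2), only $F_0$ and the monomials which need a single carry remain. After that carry they are of the form $*Z$ with $Z$ high, since at most one $s_i$ has changed.
\end{proof}

\begin{proposition}\label{div}
The function $\hat\chi$ is divisible by $q^2$, and $I(G)$ is divisible by $3q^2$ for every high $G$.
\end{proposition}

\begin{proof}
Let $v\leq4m$ be the largest even integer such that $\varpi^v$ divides $\hat\chi$, and let $\bar I=I/\varpi^v$ modulo $3$. This depends only on the restriction to $\EE$ of a polynomial over $k$.

By Lemma \ref{trunc}(2), after carries every polynomial is a combination of products $G=\prod(Q^{a_i}Z_i)^{(i)}$. Here $0\leq a_i\leq2$, and $Z_i$ either has degree less than $10$ or is a fixed form $Z$ of degree $10$. Call $G$ exceptional if every $Z_i$ is $Z$. The exceptional products agree on $\EE$ up to sign.

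Suppose that $G$ is not exceptional. Define $G'$ by exponents $0\leq a_i'\leq2$ such that $\sum(a_i'-a_i)3^i\equiv(q-1)/2\pmod{q-1}$. Then $G'=\pm G$ on $\EE$. The numbers $s_i$ and $s_i'$ are positive and differ by $1$. Let $J_0$ be the set of places where they are $1$ and $2$. At such a place the factors of $G$ and $G'$ are, in some order, $Y$ and $Q^eY$ with $(\deg Y\bmod 3,e)=(1,1)$ or $(0,2)$. By \eqref{comm},
\begin{equation}\label{split}
Q^e\bigl(\lambda Y+\Delta(QY)\bigr)=\Delta(Q^{e+1}Y),\qquad \lambda=e(\deg Y+e)\neq0 .
\end{equation}
So $Y=Y_1+Y_2$ with $Y_1$ and $Q^eY_2$ in the image of $\Delta$. Expanding, we may assume that $G$ is in the image of $\Delta_J$ and $G'$ in that of $\Delta_{J_0\setminus J}$, for some $J\subseteq J_0$. The two values of $n$ in Lemma \ref{cost} add up to
$$
2\sum(s_i+s_i')+2\#J_0\geq 8m+2(m-\#J_0).
$$
Therefore $\bar I(G)=0$ if $v<4m$ or if $G$ is high. No exceptional product is high, so it only remains to show that $v=4m$.

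If $v<4m$, the above determines the non-zero function $\hat\chi/\varpi^v$ modulo $3$ up to a scalar. The same holds for the images of $O$ under the perfect group $\Omega_7(q)$, so this function is invariant, hence constant on $\EE$. Take $G=(xfygt)^{q-1}$ in reduced form, so that $D(G)=4m$. Each equation $ab=\lambda$ has $-1$ solutions modulo $3$, so $\sum_\EE G=-(q-1)^6/2\neq0$ in $k$. This contradicts Lemma \ref{cost}(1).
\end{proof}

For $F$ of positive degree over $k$, put $\Lambda(F)=\sum_z\chi(z)F(z)=-\sum_{P\in O}F(P)$. The proposition and \eqref{stick} give:

\begin{cor}\label{vanish}
Every hyperplane meets $O$ in $1$ point modulo $q$. We have $\Lambda(F)=0$ if $\deg F<4m$, and also if $\deg F=4m$ and $\sum_nd_{i+n}3^n\geq3(q-1)$ for some $i$.
\end{cor}

\section{Equations for the ovoid}\label{equations}

Let $\HH=\bigotimes_iL^{(i)}$, with the pairing $\langle\,,\rangle$ given by $\varphi$ at each place. Let $\ell_P\in V$ be the equation of the tangent hyperplane at $P$.

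\begin{lemma}\label{frame}
For quartics $F_i$ we have $\Lambda(\prod F_i^{(i)})=\prod\varphi(F_i)$. Restriction identifies $\HH$ with the space of functions on $O$ of sum zero.
\end{lemma}

\begin{proof}
The Gram matrix of the elements $\ell_P^{q-1}\in\HH$, for $P\in O$, is $0$ on the diagonal and $1$ elsewhere. Its rank is $q^3=\dim\HH$, so they span $\HH$. The pairing $\Lambda(hh')$ has the same Gram matrix, so the two pairings agree. In particular restriction is injective, and each $\ell_P^{q-1}$ has sum zero.
\end{proof}

We now turn to products $F=\prod F_i^{(i)}$ of multidegree $(7,3,4,\ldots,4)$. Say that a place $i\geq2$ is \emph{special} if $\varphi(F_i)=0$, and that $1$ is special if $\Delta F_1=0$. Say that $0$ is special if $F_0\in\Delta S_9$, or if $F_0=a^2x^2y^2t$ in some frame (the \emph{spin case}).

\begin{proposition}\label{local}
If two places are special, then $\Lambda(F)=0$.
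\end{proposition}

\begin{proof}
A multiple of a cube contributes nothing. At a place $i\geq1$ this follows from Corollary \ref{vanish}. At place $0$ it follows from Lemma \ref{frame}, since some place $i\geq1$ is special. So each $F_i$ only matters in $\bar S/Q\bar S$. In the spin case $\Lambda(F)$ has bounded degree in the frame, so we may take the frame to be rational, and then standard.

We choose $G_i\in S$ with $*G_i=F_i$ in $\bar S/Q\bar S$ as follows.
\begin{itemize}
\item If $i\neq1$ is not special, we arrange that $QG_i\in\Delta S$, by \eqref{split}.
\item If $i\neq1$ is special and not the spin place, then $F_i=\Delta F'\equiv-\Delta^2(QF')$ modulo $Q$, and we take $G_i\in Q^2\Delta S$.
\item If $1$ is special, we take $G_1\in Q^2S$, by Lemma \ref{trunc}(3).
\item In the spin case, $G_0$ is a multiple of $b^2f^2g^2t$. Then $QG_0$ is a sum of cubes times harmonic sextics, and these sextics lie in $\Delta S$ by \eqref{comm}.
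\end{itemize}
Lift $G=\prod G_i^{(i)}$ to the Witt ring, keeping the factors $Q$. We have $D(G)=4m+2$, $s_1=3$, and $s_i=2$ elsewhere. By \eqref{stick} we must show that $9q^2$ divides $I(G)$.

Define the integral sextic $W$ by $(Q^{(i)})^3=Q^{(i+1)}+3W^{(i)}$. Modulo $9$, the quadratic character of $Q$ is $\prod(Q^{(i)}+3W^{(i-1)})$, so we may multiply $G$ by it. We then replace $(Q^{(i)})^3$ by $Q^{(i+1)}+3W^{(i)}$ at each special place, except that at the spin place we carry the cubes of $QG_0$. Modulo $9$ the result is $G^\sharp+3\sum R_i$, where $R_i$ collects the terms with a factor $W^{(i-1)}$.

The polynomial $G^\sharp$ is high at $i+1$ for each special $i$. Before the carries $D$ was $2m+2$, and we had a factor $\Delta$ at each of the $m-1$ places other than $1$. The spin place increases $D$ by $2$ and keeps all these factors. Any other special place increases $D$ by $4$ and destroys at most the factor $\Delta$ at the next place. So $n\geq4m+4$, and $9q^2$ divides $I(G^\sharp)$ by Lemma \ref{cost}(2).

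The term $R_i$ is obtained by putting $W^{(i-1)}$ in the place of one factor $Q^{(i)}$, which lowers $s_i$. It prevents the carry at a special place $i$ only if no factor $Q$ has come in from place $i-1$. So $R_i$ is high after carries, unless $i=1$, we are in the spin case, and $1$ is special. In that case $R_1\equiv\pm W^{(0)}G/Q^{(1)}$ on $\EE$ modulo $3$. Every monomial of $W$ involves two of $r_0,r_1,r_2,t^2$, so every monomial of $WG_0$ allows two carries, and $W^{(0)}G/Q^{(1)}$ becomes high at $1$. In all cases $3q^2$ divides $I(R_i)$ by Proposition \ref{div}.
\end{proof}

Let $\HH^+=\bigotimes_{i\geq1}L^{(i)}$ and $\VV=V^{(1)}\otimes\bigotimes_{i\geq2}L^{(i)}$. We identify $V^{(1)}$ with the space of cubes. For $c\in S_7$ define $M(c):\VV\to\HH^+$ by $\langle M(c)h,h'\rangle=\Lambda(chh')$. By Proposition \ref{local},
$$
M(c)=M_1(c)+\sum_{j\geq2}M_j(c),
$$
where $M_1(c):V^{(1)}\to L^{(1)}$ acts only at place $1$, and $M_j(c)\in V^{(1)}\otimes\mathrm{End}(L^{(j)})$. These terms are determined up to \emph{scalars}, by which we mean multiplications by elements of $V^{(1)}$. Let $K$ be the set of $j\geq2$ for which $M_j$ is not scalar. The map $M$ kills the multiples of $Q$, and $M(u^3F)=\varphi(F)u^3$.

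Let $u,v$ run over a frame, with dual basis $u^\vee$; thus $a^\vee=b$ and $t^\vee=-t$. For a quintic $c$ and $h\in\VV$ we have, on $O$,
\begin{equation}\label{expand}
c\,h=\sum_{u,v}u^\vee v^\vee\,M(cuv)h .
\end{equation}
Indeed, the left side is in $\HH$ by Corollary \ref{vanish}, and both sides have the same pairing with $\HH$. Write $M\cdot M'$ for the bilinear form $\langle Mh,M'h'\rangle$ on $\VV$. For scalars this amounts to their product in $L^{(1)}$. Multiply \eqref{expand} by $c'h'$, where $c'$ is a quintic with $cc'=a^3c''$, and apply $\Lambda$. We get
\begin{equation}\label{flat}
M(c'')\cdot a^3=\sum_{u,v}M(cuv)\cdot M(c'u^\vee v^\vee).
\end{equation}

Let $\Sigma$ be the spin module of $\mathrm{Spin}_7$, with weight vectors $e_\mu$ for $\mu\in\{\pm\frac12\}^3$, and let $\Sigma^F$ be its Frobenius twist. The simple module of highest weight $(2,2,2)$ is $N=\Sigma\otimes\Sigma^F$. Its weights $\mu+3\mu'$ are the elements of $\{\pm1,\pm2\}^3$.

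\begin{lemma}\label{spin}
The map $M$ induces a linear map $\nn:N\to V^{(1)}$, whose value $\nn_{222}$ on the highest weight vector is $M(a^2x^2y^2t)$. If $c$ has weight $w$ with $|w|\geq4$, then $M(c)$ is a multiple of $\nn_w$, and is zero if $w$ is not a weight of $N$. Moreover, $M(axyr_0(r_1-r_2))$ is a multiple of $\nn_{111}$.
\end{lemma}

\begin{proof}
The span of the forms $a^2x^2y^2t$ in $\bar S$ is killed by $Q$. By Lemma \ref{trunc}(1), its image in $\bar S/Q\bar S$ has no weight with a zero coordinate. A simple module whose highest weight ends in $1$ has such a weight, so this image is $N$. Now $M$ factors through the quotient of $S_7$ by $QS_5$ and the spaces $u^3\ker\varphi$. There $a^2x^2y^2t$ is still a highest weight vector. The kernel of the map from this quotient to $\bar S/Q\bar S$ is zero or simple of highest weight $(3,0,0)$, so it does not meet the span. Thus $M$ is defined on $N$, where it is scalar by Proposition \ref{local}.

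The weights $(2,2,2)$, $(2,2,1)$, $(2,1,1)$ and $(2,2,0)$ have multiplicities $1,1,1,0$ in $\bar S_7/Q\bar S_5$, which gives the second claim. In weight $(1,1,1)$, the kernel of $Q$ in $\bar S_7$ is spanned by $Q^2axy$ and $axy(r_0-t^2)(r_1-r_2)$. The latter is $2axyr_0(r_1-r_2)$ modulo $Q$.
\end{proof}

\begin{lemma}\label{oneplace}
The set $K$ has at most one element.
\end{lemma}

\begin{proof}
Let $j\neq j'$ be in $K$. Contracting $M_j$ and $M_{j'}$ with suitable elements of $\ker\varphi$ gives non-zero maps $D,D':S_7\to V^{(1)}$. They kill $N$, $\Delta S_9$, and the multiples of $Q$ and of cubes. Contract \eqref{flat} in the same way, for $c=a^2xy^2$ and $c'=a^2xg^2$. Only $u=v=g$ gives two weights of norm less than $4$, so $D(c_0)D'(c_0)=0$ for $c_0=a^2xr_2^2$. The frames form an irreducible variety, so we may assume that $D(c_0)=0$ in all frames.

The map $D$ kills the kernel of $\Delta^2$ in $\bar S_7$. For weights with a zero coordinate this is Lemma \ref{trunc}(1), and for $|w|\geq4$ it is Lemma \ref{spin}. In weight $(1,1,1)$ the kernel has dimension $5$, and is spanned by four multiples of $Q$ and a vector of $N$. Since the forms $\Delta^2c_0=a^2x$ span $\Delta^2\bar S_7$, we get $D=0$, a contradiction.
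\end{proof}

\begin{proposition}\label{rankone}
Either $\nn=0$, or $\nn=\sigma\otimes\tau$ with $\sigma\in\Sigma^*$ and $\tau:\Sigma^F\to V^{(1)}$ of rank at least $2$.
\end{proposition}

\begin{proof}
By Lemma \ref{spin}, equation \eqref{flat} for $c=c'=a^2x^2t$ reads
$$
\nn_{2,2,2}\,\nn_{2,2,-2}+\lambda\,\nn_{2,2,1}\,\nn_{2,2,-1}=0
$$
for a constant $\lambda$. This holds as an identity of polynomials, since $Q$ has rank $7$. The four entries form a $2\times2$ matrix. Under the group $\mathrm{SL}_2$ acting on $y,g,t$, the quadratic forms in the entries are the sum of the determinant and a simple module which contains the square of an entry. So the determinant vanishes in every frame.

We have $\bigwedge^2\Sigma=\mathfrak{so}_7\oplus V$, and this minor generates the simple module $\mathfrak{so}_7\otimes\mathfrak{so}_7^F$. The annihilator of $\mathfrak{so}_7$ has dimension $7$ and contains no form of rank $2$. It therefore meets $\bigwedge^2U$, for $U\subseteq\Sigma^*$ of dimension $r\geq2$, in dimension at most $\min(7,\binom{r-2}2)$. If a component of $\nn$ had rank $r\geq2$, twice this number would be at least $\binom r2$, which fails for $r\leq8$. So the components of $\nn$ form a linear space of tensors of rank at most $1$. They have a common factor in $\Sigma^*$ or in $\Sigma^{F*}$, and it remains to see that the second case forces $\nn=0$.

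Modulo $Q$ we have
$$
b^3\cdot a^2x^2y^2t=-t^3\cdot ab^2x^2y^2-x^3\cdot ab^2fy^2t-y^3\cdot ab^2gx^2t .
$$
Multiply by $(a^3)^2$ at place $1$ and by quartics with $\varphi=1$ at the later places, and apply $\Lambda$. The map $M$ is scalar on all four forms of degree $7$, and $\varphi(vua^2)=\langle v,a\rangle\langle u,a\rangle$. Hence $\langle\nn_{222},a^3\rangle=0$. This says that $\langle\nn(s\otimes s^F),a^3\rangle=0$ for every isotropic $a$ and every $s\in a\Sigma$.

Suppose that $\nn=\sigma'\otimes\tau'$ with $0\neq\tau'\in\Sigma^{F*}$ and $\sigma':\Sigma\to V^{(1)}$. Then $\langle\sigma'(as),a^3\rangle=0$ for all $s$ and all isotropic $a$. The products $a_ia_j^3$ of coordinates are linearly independent on the quadric, so $\sigma'=0$.
\end{proof}

Call a linear map $\nu:V^{(1)}\to L^{(1)}$ a \emph{multiplier} if $u\,\nu(v)=v\,\nu(u)$ on $O$ for all $u,v$. It then has a value $\nu(u)/u$ at each vector $P$ above $O$. Let $L'=L^{(j)}$ if $K=\{j\}$, and $L'=k$ if $K$ is empty. When $M_1(c)$ is a multiplier, $M(c)$ has a self-adjoint value $M_P(c)\in\mathrm{End}(L')$.

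\begin{lemma}\label{mult}
The product of two multipliers $\nu,\nu'$ is the element $e\in L^{(1)}$ given by $\varphi(euv)=\varphi(\nu(u)\nu'(v))$. Hence \eqref{flat} holds for the operators $M_P$ whenever its terms have values.
\end{lemma}

\begin{proof}
By Lemma \ref{frame}, $\varphi(\nu(u)\nu'(v))$ is a linear function of $uv\in L^{(1)}$, so $e$ exists. By the same lemma, $(\nu\nu'-e)h$ is orthogonal to $\HH$ for every $h\in\bigotimes_{i\neq1}L^{(i)}$, so it is constant on $O$. Take for $h$ a power of $\ell_P$, which vanishes only at $P$, and vary $P$.
\end{proof}

\section{The degenerate case}\label{degenerate}

From now on we work with a sequence of ovoids with $q\to\infty$ and a non-principal ultrafilter. It is enough to prove each statement for almost all members of every such sequence. Let $\Omega$ be the ultrapower of $k$. If $K=\{j\}$, write $\theta=3^j$ and $R=P^\theta$.

By Lemma \ref{oneplace}, $M$ has a bounded number of coefficients. Choose a countable algebraically closed field $k_0\subset\Omega$, stable under $\theta^{\pm1}$, over which $M$ and the space of forms of each fixed degree vanishing on $O$ are defined. We enlarge it when necessary to contain finitely many other data. Call $P\in O$ \emph{generic} if it lies in no subset of density tending to $0$ defined by polynomial equations in $(P,R)$ over $k_0$. By countable saturation, every subset of positive density contains generic points. For such a point let $E=k_0(P)$, let $Z$ be its locus over $k_0$, and let $d=\dim Z$.

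In a rational frame where $a$ is tangent at a point of $O$, the functions $x/a,y/a,t/a$ map the rest of $O$ bijectively to $\Fq^3$. A non-zero polynomial of degree $o(q)$ has $o(q^3)$ zeros there. Hence
\begin{equation}\label{trdeg}
d\geq3,\qquad \operatorname{trdeg}k_0(P,R)\geq6\ \text{ if $j$ and $m-j$ are unbounded}.
\end{equation}
For the second claim we use $P$ as the variable if $j\leq m/2$, and $R$ otherwise.

\begin{proposition}\label{nonzero}
We have $\nn\neq0$.
\end{proposition}

\begin{proof}
Suppose that $\nn=0$, so that $M$ vanishes in all weights with $|w|\geq4$. Let $V_5=\langle x,f,y,g,t\rangle$ and $Q_5=Q-ab$. For a quintic $G$ in $V_5$, the operator $M(a^2G)$ depends only on $G$ modulo $Q_5$ and cubes. The weights of $G$ which can contribute are those of $V_5$, and they have multiplicity $1$ in this quotient. So $M(a^2G)=A(\Delta^2G)$ for a linear function $A$ on $V_5$. The operators $B=M(ax^2r_2^2)$ and $H=M(x^2tr_2^2)=M(x^2tr_0^2)$ are values of $A$ in another frame. Equation \eqref{expand} gives
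\begin{equation}\label{degexp}
a^2x^2t\,h=\bigl(2xtA(x)+2atB+x^2H''+axH'+a^2H\bigr)h
\end{equation}
for some operators $H',H''$.

We first show that $A(x)$ has values. Let $\nu$ be its part at place $1$. Apply \eqref{degexp} to $u\otimes h_2$ and $v\otimes h_2$, and cross-multiply. At a generic $P$ we get a linear relation between $xt,at,x^2,ax,a^2$ with coefficients in $E^3$. For a general frame over $k_0$, the differentials of $x/a$ and $t/a$ are independent on $Z$, so these coefficients vanish. Thus the cubic $r=u\,\nu(v)-v\,\nu(u)$ vanishes at all generic points, in every frame. By \eqref{expand} shifted by one place, multiplication by $r$ times a quadric acts on at most three places. Its rank is then $0$ or at least $27^{m-3}$, so $r$ vanishes on $O$ or has a support of positive density. Hence $\nu$ is a multiplier.

Fix a generic $P$ and a frame over $k_0$, normalize $a(P)=1$, and evaluate all operators at $P$. Apply \eqref{flat} to $c=a^2xy^2$ with $c'=a^2xg^2$, $ax^2g^2$, $a^2tg^2$, and to $c=ax^2y^2$ with $c'=a^2tg^2$. Each time only the term $u=v=g$ survives. We get
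$$
A(x)^2=B,\quad BA(x)=x(P)^3,\quad A(t)A(x)=A(x)A(t),\quad A(t)B=H,
$$
where the third identity holds because the left side of \eqref{flat} is symmetric. Varying the frame of $V_5$, we see that the $A(w)$ commute and that $A(w)^3=w(P)^3$. They generate a local $E^3$-algebra with residue field $E$, which acts on $L'\otimes E^3$. So $3^d$ divides $\dim L'$. It follows that $K=\{j\}$, that $d=3$, and that $L'\otimes E^3\cong E$.

After extending scalars to $E$, this module is $E[z_1,z_2,z_3]/(z_i^3)$; let $\mm$ be its maximal ideal. Move the frame, keeping $a$, so that $b=\ell_P$. This changes the $A(w)$ by scalars, and they now generate $\mm$. Evaluating \eqref{degexp} at $P$ shows that the evaluation $\ev_R$ kills the image of $H=A(x)^2A(t)$, for every frame of $V_5$. These products generate $\mm^3$. Otherwise, as in the proof of Lemma \ref{trunc}(3), some $Q_5w\neq0$ would depend on only three variables modulo cubes, whereas none of its directional derivatives vanishes. So $\ev_R$ kills $\mm^3$, which has codimension $10$.

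If $j$ is bounded, $\ev_R$ comes from a non-zero $E^3$-linear form on the field $E$. It then kills no non-zero ideal of $E\otimes_{E^3}E$, a contradiction.

Otherwise the derivations of $k_0(R)$ extend to derivations which kill $E$. This is clear if $m-j$ is bounded, and follows from \eqref{trdeg} if it is not. So the quadrics in $\mm^3$ vanish on the Frobenius neighbourhood of $R$ in its locus. This neighbourhood has algebra $\Omega[z_1,z_2,z_3]/(z_i^3)$, where the $z_i$ are affine coordinates centred at $R$. The image of $L$ in it has dimension at most $10$, so it consists of the polynomials of degree at most $2$. Multiplying by the $z_i$, we see that every affine coordinate centred at $R$ is linear in them. The equation of the quadric then says that $Q_5$ vanishes on a $3$-dimensional subspace, which is impossible.
\end{proof}

\section{The ovoid in the non-degenerate case}\label{nondegenerate}

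We now have $\nn=\sigma\otimes\tau\neq0$. Call a frame \emph{adapted} if $\sigma(e_{-++})\neq0$ and $\sigma$ kills every $e_\mu$ other than $e_{-++}$ and $e_{+--}$. Such frames exist for both orbits of $\mathrm{Spin}_7$ on $\mathbb P(\Sigma^*)$. In either case their vectors $e_{+++}$ span $\ker\sigma$, since $e_{+++}$ generates this space under the stabilizer of the line $k\sigma$. Put
$$
l=xy^2-a^2f-ayt,\qquad l'=x^2y-a^2g+axt .
$$
The substitution $(x,f,y,g)\mapsto(y,g,-x,-f)$ preserves adapted frames and takes $l$ to $l'$.

\begin{lemma}\label{normal}
The spinor $\sigma$ is not pure, so its stabilizer is a group $G_2$. After rescaling $x$ and $f$, every adapted frame satisfies
\begin{equation}\label{leq}
a^2l\,h=\bigl(y^2A_1+2xyA_2+2axB_1+2ayB_2+a^2C\bigr)h,
\end{equation}
where $A_i,B_i,C$ are values of $M$, and the $A_i,B_i$ kill $a^3\otimes\bigotimes_{i\geq2}L^{(i)}$.
\end{lemma}

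\begin{proof}
In an adapted frame, $\nn_w=0$ for $w=(2,-1,2)$ and for all $w\in\{1,2\}^3$ except $(1,2,2)$ and $(2,1,1)$. Let $\rho=M(a^2bx^2y^2)$ and $\kappa=M(a^2xy^2gt)$ be the scalars of these two weights. Equation \eqref{expand} for $c=a^2xy^2$ reads
$$
c\,h=\bigl(-af\rho+yt\kappa+y^2A_1+2xyA_2+2axB_1+2ayB_2+a^2C\bigr)h .
$$
Here $A_1=M(a^2xr_1r_2)$, $A_2=M(a^2yr_1r_2)$, $B_1=M(ay^2r_0r_1)$ and $C=M(xy^2r_0^2)$. Also $B_2=M(axyr_0r_2)=M(axyr_0r_1)$ by Lemma \ref{spin}.

Apply \eqref{flat} with $c'=a^2xr_2$, $ax^2r_2$, $xy^2r_0$ and $x^2yr_0$. Each time the left side is zero, since $c''$ is $y^3$ times a quartic of non-zero weight. Using $\varphi(r_1r_2)=2$, we obtain in turn
$$
\kappa^2=-\rho\,a^3,\qquad \rho\cdot A_1=0,\qquad \rho\cdot B_1=0,\qquad \rho\cdot B_2=0 .
$$
By symmetry $\rho\cdot A_2=0$. Up to non-zero constants, $\rho=\sigma(e_{-++})\tau(e_{+++})$ and $\kappa=\sigma(e_{+--})\tau(e_{+++})$. Since $\tau$ has rank at least $2$, some adapted frame has $\rho\neq0$. There $\kappa\neq0$, so $\sigma$ is not pure, and $\kappa=\lambda a^3$, $\rho=-\lambda^2a^3$ with $\lambda\neq0$. The ratio of $\rho$ to $\kappa$ is constant on the $G_2$-orbit of this frame, so by density these formulas hold on the whole orbit. Every adapted frame is a rescaling of one in this orbit, and rescaling $x$ makes $\lambda=1$.
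\end{proof}

Call the frames with $\lambda=1$ \emph{normal}. The line $k\sigma$ is rational over $\Fq$, so we may assume that $G_2$ and its hexagon are the standard ones, defined over $\mathbb F_3$. The group $G_2(q)$ is transitive on pairs of opposite points. So any two points of $O$ have tangent forms $a,b$ in some rational normal frame; we call such a frame \emph{based}.

We use the following classical facts \cite{tits,hvm,jantzen}. The lines of the hexagon form a smooth homogeneous $5$-fold $Y$ of degree $18$ and index $3$. Its coordinate ring is generated by the $14$-dimensional space $\XX=H^0(Y,\mathcal O(1))$, with quadratic relations \cite{ramanathan}. In characteristic $3$ there is a bijective morphism $\pi:\QQ\to Y$, the quotient by the infinitesimal group generated by the short root vectors. It defines a duality of the hexagon whose square is the Frobenius map. It identifies $\XX$ with a space of cubics which contains the cubes, with simple quotient. The cubes define a map $Y\to\QQ$ of degree $9$. We call the fibres of $\pi$, which have length $27$, \emph{leaves}.

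\begin{lemma}\label{leaf}
In a normal frame $l,l'\in\XX$, so the chart $a=1$ of $Y$ has coordinates $x^3,y^3,t^3,l,l'$. No non-zero element of $L$ vanishes on a leaf.
\end{lemma}

\begin{proof}
It suffices to treat a based frame. Let $U$ be the unipotent radical of the stabilizer of $ka$ in $G_2$, and let $u\in U(\Fq)$. In the chart $a=1$, equation \eqref{leq} shows that $l$ and $l\circ u$ agree on $O$ with elements of $\HH^+$. Their difference is a polynomial of degree at most $2$ in $x,y,t$, so it is constant by Lemma \ref{frame}. As $q$ is large, this holds for all $u\in U$. The weight of $l$ is a long root, so the three short root vectors of $U$ kill $l$. They span the tangent spaces of the leaves, so $l\in\XX$.

All leaves are conjugate. The leaf through the origin has algebra $k[x,y,t]/(x^3,y^3,t^3)$, with $f=xy^2-yt$ and $g=x^2y+xt$. The coefficient of $x^2y^2t^2$ in a quartic equals $\varphi$. By weights it suffices to check this on $r_1^2,r_2^2,r_1t^2,r_2t^2$, where both are $1$; on $r_1r_2$, where both are $-1$; and on $t^4,bxyt,afgt$, where both are $0$. Since $\varphi$ is non-degenerate on $L$, the claim follows.
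\end{proof}

For a generic $P$, let $r$ be the rank of $dl,dl'$ on $Z$. Then $d\leq3+r$. If equality holds, the ideal of $Z$ is stable under $\partial_x,\partial_y,\partial_t$ in the coordinates $x,y,t,l,l'$. In that case $Z$ contains the leaf through $P$, and no non-zero element of $L$ vanishes on $Z$.

\begin{proposition}\label{unitary}
Suppose that in every based frame $C$ acts only at place $1$. Then $O$ belongs to a single projective equivalence class, which depends only on $q$.
\end{proposition}

\begin{proof}
In a based frame, \eqref{leq} gives $a^3l=e^3$ on $O$ away from $a=0$, for some $e\in L$. The same holds for $l'$. These identities hold on $Z$, so $r=0$ and $d=3$.

Choose a based frame with $a$ tangent at the generic point $P$, and an opposite based frame. In the chart $b=1$ the latter has coordinates $x_1,y_1,t_1,l_1,l_1'$ centred at $P$. The first three are local parameters of $Z$, and we give them orders $1,1,2$. The functions $l_1,l_1'$ are cubes on $Z$, so they have order at least $3$. By Lemma \ref{leaf}, $l/b^3$ is a polynomial in $x_1^3,y_1^3,t_1^3,l_1,l_1'$. Under the torus of $G_2$ it is homogeneous of weight $9$ for the weights $3,3,6,3,3$, so it has order at least $9$. Similarly $a/b$ has order at least $4$. Hence $e/b^2$ has order at least $7$. The restriction of $L$ to the leaf at $P$ is injective and graded, so $e\in\langle a^2,ax,ay\rangle$.

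In the chart $a=1$, whose origin is in $O$, the functions $l$ and $l'$ are therefore cubes of linear forms in $x,y$. Consider the binary quartic $F=x^2y^2+xl+yl'$. The points of $O$ other than $P$ are given by
$$
f=-\partial_xF-yt,\qquad g=-\partial_yF+xt,\qquad b=F-t^2,\qquad (x,y,t)\in\Fq^3 .
$$
Since $b$ vanishes only at the origin, $F$ takes non-square values at all $(x,y)\neq0$. By Weil's bound, $F$ is a constant times $G^2$ for an irreducible quadratic form $G$. The coefficient of $x^2y^2$ is $1$, so $F=G^2/\operatorname{disc}G$. The group $\mathrm{GL}_2(q)$, acting on $t$ through the determinant, preserves these formulas and is transitive on such quartics.
\end{proof}

\begin{proposition}\label{ree}
Suppose that $K=\{j\}$ and that, in some based frame, the part of $C$ at place $j$ is not scalar. Then $2j=m+1$ and $O$ is a Ree--Tits ovoid.
\end{proposition}

\begin{proof}
Write this part as $\sum_vv\otimes T_v$, with $v$ in a basis of $V^{(1)}$. By \eqref{leq} we have $\sum_vv\,D_v=0$ on $O$ away from $a=0$, where $D_v=u'T_v(uu'')-u''T_v(uu')$ is a cubic at place $j$. By Corollary \ref{vanish} this also holds at the remaining point. Suppose that $2j\not\equiv1\pmod m$, and use $M$ with $j$ in the role of place $0$. Then place $1$ enters only through $\varphi$, so each $D_v$ vanishes on $O$. Thus every $\ell_R^2$ is an eigenvector of the self-adjoint operator $T_v$. These vectors span $L$ and are pairwise non-orthogonal, so $T_v$ is scalar, a contradiction. Hence $2j=m+1$ and $\theta^2=3$ on $\Fq$.

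Since $j\neq m-1$, the same separation argument applies to \eqref{expand} cross-multiplied at place $1$. It shows that every $M_1(c)$ is a multiplier. Fix a quartic $G$ with $\varphi(G)=1$, and put $T(X)=M(XG)$ for $X\in\XX$. Let $P\in O$, and take a normal frame with $a(P)\neq0$. The $A_i$ and $B_i$ vanish at $P$, so \eqref{flat} for $c=a^2xy^2$ and $c'=aG$ gives $T_P(l)=C_P$. These forms $l$ and the cubes span $\XX$. By \eqref{leq},
\begin{equation}\label{eigen}
\ev_R\circ T_P(X)=X(P)\,\ev_R\qquad(X\in\XX,\ P\in O).
\end{equation}
By Lemmas \ref{frame} and \ref{mult}, the $T(X)$ therefore commute and satisfy the quadratic relations of $Y$, as elements of $L^{(1)}\otimes\mathrm{End}(L)$. In particular $T_P(X)^3=X(P)^3$.

Let $P$ be generic, and let $\Phi$ be the locus of $R$ over $\bar E$. By \eqref{trdeg}, $\dim\Phi\geq6-d\geq3-r$. The squares of the points of $\Phi$ lie in a joint eigenspace of the $T_P(X)$. There are three cases.
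\begin{itemize}
\item If $r=0$, then $d=3$ and $\Phi$ is the whole locus of $R$ over $k_0$. Its squares span $L$, so $T_P(l)$ is scalar. As $Z$ lies in no hyperplane, the $T_v$ are scalar, which is excluded.
\item If $r=1$, some $T_P(X)$ generates an inseparable cubic extension of $E^3$. Its eigenspace is the image of $(T_P(X)-X(P))^2$, which is totally isotropic. So $\Phi$ lies in a plane of $\QQ$, and $d=4$.
\item If $r=2$, the operators $T_P(l),T_P(l')$ generate an extension of degree $9$, and the joint eigenspace has dimension $3$. So $\Phi$ is a line, and $d=5$.
\end{itemize}
Thus $d=3+r\geq4$, and no non-zero element of $L$ vanishes on $Z$. Moreover $Z$ is a complete intersection, so its sections of $\mathcal O(1)$ are linear forms. The same holds for the locus of $P^3$, and hence every multiplier is a scalar.

The $T(X)$ now have linear entries. They make $L\otimes\mathcal O_\QQ$ the direct image of a Cohen--Macaulay sheaf $\FF$ on $Y$, which is a vector bundle of rank $3$. By \eqref{eigen}, $\ev_R$ factors through the fibre of $\FF$ at $\pi(P)$. So $\Phi$ is a line and $d=5$. Thus the generic fibre of $\FF$, and by closure every fibre, is the space of quadrics on a line of $\QQ$. That is, $\FF=\mathrm{Sym}^2\,\mathcal U^*$ for a family $\mathcal U$ of lines of $\QQ$ parametrized by $Y$. Let $\zeta$ be the hyperplane class of $Y$, and write $c_1(\FF)=n\zeta$. Comparing Hilbert polynomials gives $18(n+\frac92)=27\cdot2\cdot\frac52$. So $n=3$ and $c_1(\mathcal U^*)=\zeta$.

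The hexagon lines through a point $z$ form a line of $Y$, on which $\mathcal U\cong\mathcal O\oplus\mathcal O(-1)$. The corresponding lines of $\QQ$ have a common point $\gamma(z)$, and this defines a morphism $\gamma:\QQ\to\QQ$. Let $\xi$ be the hyperplane class of $\QQ$, with $\gamma^*\xi=e\xi$. On the variety of flags, $c_2(\mathcal U)=e\xi(\zeta-e\xi)$. Pushing forward to $Y$ gives $e-e^2=0$. The map $\gamma$ is not constant, since $L=H^0(\FF)$. So $\gamma$ is a projective automorphism of $\QQ$. It is defined over $\Fq$, and
$$
P^\theta\in\gamma(\pi(P))\qquad\text{for all }P\in O .
$$

Applying $\theta^{-1}$ gives $P\in\gamma^{1/\theta}(\pi(R^{1/3}))$. For generic $P$, the pair $(P,R)$ is a generic point of the $6$-fold $\{R\in\gamma(\pi(P))\}$, so this second relation holds on all of it. For fixed $R$, the points $P$ of this $6$-fold form a hexagon line. Hence $\gamma^{1/\theta}$ preserves the hexagon, and $\gamma\in G_2(q)$.

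So $\delta=\theta^{-1}\gamma\pi$ is a duality of $H(q)$ with $\delta^2$ linear, and $P\in\delta(P)$ for all $P\in O$. Then also $\delta^2P\in\delta(P)$, so $P$ and $\delta^2P$ are equal or collinear in the hexagon. This condition is given by quadrics. By Lemma \ref{frame} it holds at every point of $\QQ$. If $\delta^2$ moved a line, two suitable points of that line and their images would form a quadrangle in the hexagon. So $\delta$ is a polarity, and $O$ is the set of its $q^3+1$ absolute points.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Propositions \ref{nonzero}, \ref{unitary} and \ref{ree}, for large $q$ the ovoids which are not of Ree--Tits type form at most one projective equivalence class. The unitary ovoid is not of Ree--Tits type, since its stabilizer is different. So that class is the class of the unitary ovoid.
\end{proof}

\end{document}
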